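\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathbb V}
\newcommand{\sA}{\mathcal A}
\newcommand{\sE}{\mathcal E}
\newcommand{\sG}{\mathcal G}
\newcommand{\sH}{\mathcal H}
\newcommand{\sM}{\mathcal M}
\newcommand{\sV}{\mathcal V}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fp}{\mathfrak p}
\newcommand{\e}{\epsilon}
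\newcommand{\eb}{\bar\epsilon}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\YM}{\mathrm{YM}}

\begin{document}

\title{Einstein Gravity and Limits of String Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the low-energy limit of bosonic string theory in arbitrary genus. We prove that, along Witten's Lorentzian contour, the Polyakov measure for massless states converges on the moduli space of metric graphs to the Feynman measure of Einstein gravity coupled to a two-form and a dilaton, ghosts and contact terms included. For open strings the limit is Yang--Mills theory, at every loop order. These results follow from an averaging theorem for the string measure and a rigidity theorem for local field theories.
\end{abstract}
\maketitle

\section{Introduction}

The purpose of this paper is to prove in every genus a statement whose tree-level form was discovered by Neveu--Scherk, Yoneya and Scherk--Schwarz \cite{NS,Yo,SS}: as $\alpha'\to0$, closed strings become Einstein gravity and open strings become Yang--Mills theory. We deal with the bosonic string. Complexified space-time is $\V=\C^{26}$, with bilinear form $x\cdot y$.

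\smallskip

A massless state of the closed string consists of a null momentum $p$ and two polarizations $\e,\eb\in p^\perp$. Given $n$ such states with $\sum p_j=0$, the genus $g$ amplitude is the integral over $\sM_{g,n}$ of the form
\begin{equation}\label{polyakov}
\omega_{g,n}=d\nu_g\wedge\Big[\exp\Big(-\sum_{i,j}D_i\cdot D_j\,\mathfrak g(z_i,z_j)\Big)\Big]_{\mathrm{lin}},
\end{equation}
where $D_j=\sqrt{\alpha'}\,p_j+\e_j\partial_{z_j}+\eb_j\bar\partial_{z_j}$. Here $\nu_g$ is the Polyakov measure, $\mathfrak g$ is a Green function, and the bracket selects the part which is linear in each polarization. Of the terms with $i=j$, only the mixed derivative, which is regular on the diagonal, contributes. The part of the exponent which does not involve polarizations is $-\alpha'\mathcal F$, where $\mathcal F$ is the archimedean height pairing of the divisor $\sum p_jz_j$ with itself.

\smallskip

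In a massless field theory, a graph $G$ with edge set $E$ contributes the integral over $\R_{\geq0}^E$ of a measure of the form
\begin{equation}\label{feynman}
P_G(Y)\exp(-i\,\phi_G/\psi_G)\,d\pi_G,\qquad d\pi_G=\psi_G^{-13}\prod_{e\in E}dY_e.
\end{equation}
Here $\psi_G$ and $\phi_G$ are the Symanzik polynomials, and $P_G$ is a rational function determined by the Feynman rules. Summing over graphs with $g$ loops and $n$ legs, one gets a measure $\mu_{g,n}$ on the moduli space of metric graphs, which we call the \emph{Feynman measure} of the theory. The case which concerns us most is the Einstein--Hilbert action for a metric $\mathsf g$, coupled to a two-form $B$ and a dilaton $\Phi$:
\begin{equation}\label{einstein}
\frac1{\varkappa^2}\int\sqrt{|\mathsf g|}\,e^{-2\Phi}\Big(R+4\,\partial_a\Phi\,\partial^a\Phi-\frac1{12}H_{abc}H^{abc}\Big),\qquad H=dB.
\end{equation}

\smallskip

Amini, Bloch, Burgos Gil and Fres\'an \cite{ABBF} divided the comparison of string and Feynman amplitudes into two problems. They solved the first one, by showing that $\alpha'\mathcal F$ tends to $\phi_G/\psi_G$. The second, which they left open, is the convergence of the string measure to a combination of the $\pi_G$. This is the problem we solve here.

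There are two difficulties. The Polyakov measure has a pole $|q|^{-4}$ along the boundary, caused by the tachyon, so the Feynman measure is not its leading term. In genus one, for instance, it is the constant term $24^2$ of $|q^{-1}+24+\cdots|^2$ which counts the states of \eqref{einstein}. Moreover, \eqref{einstein} has vertices of every valence, so the limit must charge cones of all dimensions. The mass of the smaller cones receives contributions from the tachyon, from all the massive states, and from the interiors of the spaces $\sM_{0,m}$.

\smallskip

To state the results, we fix a system of string vertices, for example the hyperbolic ones of Costello and Zwiebach \cite{CZ}. It decomposes the fundamental class of $\sM_{g,n}$ into cells indexed by stable graphs. In each cell, surfaces running through compact families are joined by cylinders of lengths $s_e\geq0$. Witten's $i\varepsilon$ prescription \cite{Wi} replaces each $s_e$ by an imaginary number $iY_e/\alpha'$. The direct image of $\omega_{g,n}$ under the map $(Y_e)_{e\in E}$ is then a measure on the tropical moduli space. We denote by $\nu^{\alpha'}_{g,n}$ its restriction to the open subset of metric graphs, that is, of tropical curves whose vertices have genus zero. A \emph{test function} is a compactly supported function on this subset which is smooth on each cone and independent of $Y_e$ when $Y_e$ is small.

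\begin{thm}[cf. Theorem \ref{main-closed}]\label{intro-closed}
There exist a non-zero value of $\varkappa$ and a choice of gauge and field variables for the action \eqref{einstein}, independent of $g$ and $n$, with the following property. For $2g-2+n>0$, all massless external states and all test functions $f$,
\[
(\alpha')^{-12g-1}\int f\,d\nu^{\alpha'}_{g,n}=\int f\,d\mu_{g,n}+O(\alpha'),
\]
where $\mu_{g,n}$ is given by the $g$-loop Feynman rules of \eqref{einstein}, ghosts included. Up to a divergence in the variables $Y_e$, it is the measure of the linear Feynman gauge, whatever the string vertices.
\end{thm}

\begin{thm}[cf. Theorem \ref{main-open}]\label{intro-open}
For open strings with Chan--Paton algebra $\gl_r$, $r\geq2$, the $g$-loop measure multiplied by $(\alpha')^{n/2-11g-2}$ converges in the same sense to the Feynman measure of Yang--Mills theory, in the Feynman gauge with gauge-fixing fermion
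\begin{equation}\label{fermion}
\int\tr\big(\bar C\,(\partial\cdot A+a\,A\cdot A+a'\,\bar CC)\big).
\end{equation}
The constants $a$ and $a'$ depend only on the cubic string vertex.
\end{thm}

We deduce these theorems from two others. The first is analytic. It involves the tree-level effective interaction $I^\eff$ of the massless string fields, which is a power series in the fields and their momenta.

\begin{thm}[cf. Theorem \ref{averaging}]\label{intro-av}
The integral $\int f\,d\nu^{\alpha'}_{g,n}$ has a complete asymptotic expansion as $\alpha'\to0$, given by the Feynman rules of $I^\eff$.
\end{thm}

The second is algebraic. Call an interaction \emph{$T$-invariant} if it does not change when a reflection fixing all the momenta is applied to the right-moving indices only.

\begin{thm}[cf. Theorem \ref{rigid-closed}]\label{intro-rigid}
A $T$-invariant two-derivative solution of the classical master equation for the massless closed string fields, with the same three-point amplitude as \eqref{einstein}, is obtained from \eqref{einstein} by a change of gauge and field variables.
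\end{thm}

To get Theorem \ref{intro-closed}, we show that $I^\eff$ has no terms with fewer than two derivatives. A graph with vertex set $V$ then enters the expansion at the order $(\alpha')^{13g-|E|+|V|}=(\alpha')^{12g+1}$, which is the same for all graphs. Theorem \ref{intro-rigid} identifies the coefficient.

\begin{remark}
The string integrand is not modified, and no state is discarded. The compact support of $f$ is an ultraviolet and infrared cutoff, imposed in the same way on both sides. We make no claim about the total masses, which diverge in general, nor about superstrings. Space-times of lower dimension are treated in Remark \ref{lowdim}.
\end{remark}

The proof of Theorem \ref{intro-av} rests on the fact that Witten's contour stays at a fixed distance from the boundary of the moduli space and winds around it about $1/\alpha'$ times. The integrand is thus a slowly varying function times a rapidly oscillating periodic one. The mean value gives the massless propagators, and the other Fourier modes concentrate on the faces of the cones. For Theorem \ref{intro-rigid}, we must control the off-shell and ghost vertices which circulate in loops. A depth argument on the variety of null momenta reduces them to their on-shell values, and these are determined by their soft limits. The results we import are the operator formalism for free fields (Theorem \ref{operator}), the existence of string vertices, and three classical facts about \eqref{einstein}: its linearization, its three-point amplitude and Buscher's symmetry.

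\smallskip

Let us close the introduction with a discussion of earlier work. The asymptotics of heights and Green functions are developed further in \cite{BHJ,AN}. The field theory limit was computed at one loop in \cite{GSB,BK,BDS}. At two loops, Tourkine \cite{To} treated the four-graviton integrand of the type II string. Magnea, Playle, Russo and Sciuto \cite{MPRS} treated two-loop vacuum diagrams in a background field, and found the Gervais--Neveu gauge, which has the form \eqref{fermion}. In such computations the tachyon is projected out or removed by hand. The general problem was put in tropical terms in \cite{To}, and we know of no previous proof in arbitrary genus.

It is expected in physics that string field theory contains the field theory limit. The interaction $I^\eff$ and its master equation come from \cite{Sen,EMSV,AHHL}. It was compared with Yang--Mills theory to quartic order in \cite{CST}, and with gravity to cubic order in \cite{HZ}. The cohomological approach to the uniqueness of gauge interactions is that of \cite{BBH,BDGH}. The use of gauge invariance and soft limits in Section \ref{sec:contact} follows ideas of \cite{ART,Ro}, with the rescaling of momenta from \cite{CKNST}. Our depth argument is modelled on the acyclicity lemma of \cite{PS}.

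\smallskip

The rest of the text is arranged in five sections. Section \ref{sec:fields} introduces local field theories and their Feynman measures, and Section \ref{sec:rigid} contains the rigidity theorems. The string measure is defined in Section \ref{sec:string} and expanded in Section \ref{sec:asympt}. The two strands meet in Section \ref{sec:conv}.

\tableofcontents

\section{Feynman measures}\label{sec:fields}

In this section, we describe gravity and Yang--Mills theory in the Batalin--Vilkovisky (BV) formalism \cite{BBH,Co}, using the fields provided by string theory, and we attach measures to them. We speak of the \emph{closed case} and the \emph{open case}. Signs follow the Koszul rule, commutators are graded, and $O$ denotes the orthogonal group of $\V$.

\subsection{Free fields}

Let $W=\C\beta\oplus\V\oplus\C\gamma$, with summands in degrees $-1,0,1$. For $k\in\V$, define operators $d$ and $\tau$ on $W$ by
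\[
d\beta=k,\qquad dv=(k\cdot v)\gamma\quad(v\in\V),\qquad\tau\beta=\gamma,
\]
and by zero on the other summands. Put $\sE'=W\otimes W$ in the closed case and $\sE'=W\otimes\gl_r$ in the open case. We extend $d$ and $\tau$ by the Leibniz rule, so that $d^2=k^2\tau$ and $[d,\tau]=0$. Let $c$ be an odd variable of degree one, and set
\[
\sE''=c\,\sE',\qquad\sE=\sE'\oplus\sE'',\qquad b=\partial/\partial c,\qquad Q=k^2c+d-\tau b.
\]
Then $Q^2=0$ and $[Q,b]=k^2$. This is the massless part of the BRST complex of the string. It lives in degrees at most $3$. It carries a non-degenerate $O$-invariant pairing $\langle\cdot\,,\cdot\rangle$ of degree $-1$, compatible with $Q$ and $b$, which vanishes on $\sE'$ and on $\sE''$. The restriction of fields to $\sE'$ is the Feynman--Siegel gauge, and $\sE''$ contains the antifields.

\begin{lem}\label{cohomology}
If $k^2\neq0$, then $(\sE,Q)$ is acyclic. If $k\neq0$ and $k^2=0$, its cohomology consists of one copy of $P(k)$ in degree $0$ and one in degree $1$. Here $P(k)=(k^\perp/k)^{\otimes2}$ in the closed case, and $P(k)=(k^\perp/k)\otimes\gl_r$ in the open case.
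\end{lem}

\begin{proof}
The first assertion follows from $[Q,b]=k^2$. In the second case, $(W,d)$ is a complex with cohomology $k^\perp/k$ in degree zero. Hence the subcomplex $\sE'$ and the quotient $\sE''$ have cohomology $P(k)$ in degrees $0$ and $1$ respectively. The connecting map vanishes for reasons of degree.
\end{proof}

\subsection{Interactions}

For $m\geq3$, let $\A_m=\{k\in\V^m\mid\sum k_i=0\}$ and
\[
K_m=\Hom(\sE^{\otimes m},\C[\A_m]).
\]
This is a bounded complex of free $\C[\A_m]$-modules. Its differential, induced by the $Q(k_i)$, is again denoted by $Q$. A \emph{vertex} of valence $m$ is an element of $K_m$ invariant under $O\times\mathfrak S_m$. It is the Fourier transform of a Poincar\'e invariant local functional, homogeneous of degree $m$ in an $\sE$-valued field $\Psi$. Contraction with the inverse of the pairing defines the BV bracket $\{\cdot\,,\cdot\}$, which has degree one, and $Q$ is the bracket with the free action.

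An \emph{interaction} is a series $I=\sum_{m\geq3}I_m$ of vertices of degree zero satisfying the master equation
\begin{equation}\label{master}
QI+\tfrac12\{I,I\}=0.
\end{equation}
Its action is $S=\frac12\langle\Psi,Q\Psi\rangle+I$.

The \emph{weight} of a term in $K_m$ is its degree in the momenta plus the number of its arguments which lie in $\sE''$. The differential raises weights by one, and the bracket of terms of weights $w$ and $w'$ has weight $w+w'-1$.

\begin{lem}\label{parity}
The weights of a vertex of degree zero and valence $m$ are even in the closed case, and congruent to $m$ modulo $2$ in the open case.
\end{lem}

\begin{proof}
The element $-1\in O$ acts on $W$ by $-(-1)^{\deg}$, and fixes $c$. It therefore acts on a term of degree zero and weight $w$ by $(-1)^w$ in the closed case, and by $(-1)^{w+m}$ in the open case.
\end{proof}

We say that $I$ is \emph{of leading order} if each $I_m$ has weight $w_m$, where $w_m=2$ in the closed case and $w_m=4-m$ in the open case. Let $F$ be a vertex of valence $m$, degree $-1$ and weight $w_m-1$. The canonical transformation $\exp\{\cdot\,,F\}$, applied to $S$, preserves this class of interactions. It adds $QF$ to $I_m$ and does not change the lower valences. Two interactions of leading order are \emph{equivalent} if they are related by a sequence of such transformations, with $m=3,4,\dots$

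This is what we mean by a change of gauge and field variables. In the closed case, $F$ is the sum of a term linear in $\sE''$, which generates a change of variables without derivatives, and a functional on $\sE'$ with one derivative, which is added to the gauge-fixing fermion.

\subsection{Gravity and Yang--Mills theory}

Let $\sA\subset\sE''$ be an invariant graded complement to the kernel of $\tau b$. The form $\langle x,Qy\rangle$ is constant and non-degenerate on $\sA$. Hence there is an orthogonal decomposition of complexes
\[
\sE=\sE_{\min}\oplus(\sA\oplus Q\sA),
\]
whose projections are polynomial in $k$ and respect weights. It eliminates the auxiliary fields by completing a square. The complex $\sE_{\min}$ is the sum of $\sE'/\tau\sE'$ and its dual.

In the closed case, $\sE'/\tau\sE'$ consists of a two-tensor $\mathsf e$ and a scalar $\mathsf d$ in degree $0$, two vectors in degree $-1$, and a scalar in degree $-2$. Write
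\[
\mathsf g+B=\eta+\varkappa\,\mathsf e,\qquad\sqrt{|\mathsf g|}\,e^{-2\Phi}=e^{-2\varkappa\,\mathsf d},
\]
where $\eta$ is the flat metric. After a constant rescaling, the free action of $\mathsf e$ and $\mathsf d$ is the quadratic part of \eqref{einstein}, and the two vectors generate the linearized diffeomorphisms and the transformations $B\mapsto B+d\Lambda$; see \cite[\S\S2.3--2.4]{HZ}. The scalar $\beta\otimes\beta$, whose image is $k\otimes\beta-\beta\otimes k$, accounts for the exact forms $\Lambda$. Thus $\sE_{\min}$ is the minimal BV complex of the linearized theory.

The BV action of \eqref{einstein} is obtained by adding the pairing of each antifield with the BRST variation of the corresponding field or ghost. These variations contain exactly one derivative, so all terms have weight two. Pulling back to $\sE$, we get an interaction of leading order $I^\gr$. Its restriction to $\sE'$ gives the Feynman rules of \eqref{einstein} in the linear Feynman gauge, of de Donder type.

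In the open case, we denote by $C,A,\bar C$ the components of $\Psi$ along $\beta,\V,\gamma$. The complex $\sE_{\min}$ is the BV complex of free gauge fields. The BV action of Yang--Mills theory gives in the same way an interaction of leading order $I^\YM$, whose restriction to $\sE'$ is the Faddeev--Popov interaction in the Feynman gauge.

\subsection{Graphs}\label{sec:graphs}

Let $\sG_{g,n}$ be the finite set of isomorphism classes of connected graphs $G=(V,E)$ with first Betti number $g$, with $n$ labelled legs, and with all valences at least three. Put
\[
\sigma_G=\{Y\in\R_{\geq0}^E\mid\psi_G(Y)\neq0\}.
\]
This is the set where the edges of length zero form a forest. The moduli space of metric graphs is obtained by gluing the $\sigma_G$ along contractions and automorphisms. A test function is a compatible family of smooth, compactly supported functions $f_G$ on the $\sigma_G$, such that $\partial f_G/\partial Y_e=0$ for small $Y_e$.

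A \emph{flow} on $G$ is a family of momenta $k_e\in\V$ on the oriented edges and the legs, conserved at each vertex. The flows with external momenta $p_j$ form an affine space under $H_1(G,\V)$. Let $M$ be the matrix of the quadratic form $\sum Y_ek_e^2$ in an integral basis of $H_1(G)$. For $Y\in\sigma_G$ it is positive definite, so there is a unique flow $k(Y)$ with the given external momenta which is orthogonal to $H_1(G,\V)$. It depends smoothly on $Y$. By \cite[\S2]{ABBF},
\[
\det M=\psi_G,\qquad\sum_eY_e\,k_e(Y)^2=\phi_G/\psi_G.
\]
Let $\R^{26}\subset\V$ be the Euclidean real form, and let $d\ell$ be the Lebesgue measure on $H_1(G,\R^{26})$ divided by $(2\pi)^{26g}$. Set $\Delta=\sum(M^{-1})_{ab}\,\partial_{\ell_a}\cdot\partial_{\ell_b}$. For a polynomial $N$ in the flow, we define
\begin{equation}\label{fresnel}
\langle N\rangle_Y=(4\pi i)^{-13g}\,\psi_G^{-13}\,e^{-i\phi_G/\psi_G}\,\big(e^{-i\Delta/4}N\big)(k(Y)).
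\end{equation}
This is the Gaussian integral $\int\exp(-i\sum Y_ek_e^2)N(k)\,d\ell$, continued analytically from $\Im Y_e<0$. In Minkowski signature it would only differ by a constant phase. In particular,
\begin{equation}\label{derivative}
i\,\partial_{Y_e}\langle N\rangle_Y=\langle k_e^2N\rangle_Y.
\end{equation}

Fix external states $\e_j\otimes\eb_j$, or $\e_j\otimes T_j$ with $T_j\in\gl_r$ in the open case. Given an interaction $I$, let $N_G(k)$ be the contraction along $G$ of the vertices $I_{\val(v)}$, with the operator $b$ on each edge and the external states on the legs. It only involves the restriction of $I$ to $\sE'$.

\begin{defn}
The Feynman measure of $I$ is given by
\[
\int f\,d\mu^I_{g,n}=\sum_{G\in\sG_{g,n}}\frac1{|\Aut G|}\int_{\sigma_G}f_G\,\langle N_G\rangle_Y\prod_{e\in E}(-i\,dY_e).
\]
A \emph{divergence} is a functional $f\mapsto\sum_{G,e}\int_{\sigma_G}(\partial_{Y_e}f_G)\,\langle N_{G,e}\rangle_Y\,dY$, where the $N_{G,e}$ are polynomials.
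\end{defn}

By \eqref{fresnel}, each term of the Feynman measure has the form \eqref{feynman}.

\begin{prop}\label{gauge}
The Feynman measures of equivalent interactions differ by a divergence.
\end{prop}

\begin{proof}
Only finitely many valences occur in $\sG_{g,n}$, so it suffices to consider a family with $dI/dt=QF+\{I,F\}$. We use the Leibniz rule for contractions along a graph: applying $Q$ to the legs gives the sum of the terms obtained by applying $Q$ to one vertex, or $[Q,\cdot\,]$ to one edge.

Consider the sum over graphs with $F$ at one vertex, $I$ at the others, and $-ib\,e^{-iY_ek_e^2}$ on the edges. Since the external states are closed, the terms of the Leibniz rule add up to zero. On an edge, the commutator with $Q$ is $\partial_{Y_e}e^{-iY_ek_e^2}$. We integrate over the loop momenta, multiply by $f_G$, and integrate over $Y$, by parts in $Y_e$.

If $e$ is a loop, there is no boundary term, because $f_G$ vanishes near $Y_e=0$. Otherwise the boundary term contracts $e$ and puts the bracket of its two ends at the new vertex. The terms with $\frac12\{I,I\}$ cancel those with $QI$. The terms with $\{I,F\}$ and $QF$ add up to the derivative of $\int f\,d\mu^I_{g,n}$ with respect to $t$. All remaining terms contain a factor $\partial_{Y_e}f_G$, and we conclude by integrating over $t$.
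\end{proof}

\section{Rigidity of gravity and Yang--Mills theory}\label{sec:rigid}

The aim of this section is to characterize $I^\gr$ and $I^\YM$ up to equivalence. We first reduce the problem to on-shell amplitudes.

\subsection{Null momenta}

Let $X_m\subset\A_m$ be the subscheme defined by $k_1^2=\dots=k_m^2=0$. We need the following lemma both in $\V$ and in a non-degenerate hyperplane, so we denote the dimension by $D\in\{25,26\}$.

\begin{lem}\label{variety}
\begin{enumerate}
\item The sum map from tuples of non-zero null vectors to $\C^D$ is a submersion, except where the vectors are all collinear.
\item For $1\leq a\leq m-2$, the subset of $X_m$ where exactly $a$ momenta vanish has codimension at least $m+(D-1)a-1$ in $\A_m$.
\item For $m\geq3$, the scheme $X_m$ is integral, of codimension $m$.
\end{enumerate}
\end{lem}

\begin{proof}
The image of the differential of the sum map is $\sum k_i^\perp$, which gives (1). For $r$ non-zero null vectors, the fibre over zero is thus smooth of codimension $r$ in $\A_r$ away from the collinear locus. That locus has dimension $D+r-3$. Its codimension is $1$ for $r=2$ and at least $r+2$ for $r\geq3$. Taking $r=m-a$ gives (2).

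It follows that $X_m$ is smooth of codimension $m$ outside a closed subset of codimension at least $m+2$ in $\A_m$. It is therefore a complete intersection, and normal by Serre's criterion. Being a cone, it is connected, hence integral.
\end{proof}

An \emph{on-shell configuration} is a point of $X_m$ with all $k_i\neq0$, together with polarizations in the $k_i^\perp$, and matrices in the open case. By evaluating a closed vertex of degree zero on these, we get its \emph{on-shell value}, a linear form on $\bigotimes P(k_i)$.

\begin{prop}\label{depth}
Let $A$ be a vertex of valence $m\geq3$, degree zero and weight $w$, with $QA=0$. If its on-shell value is zero, then $A=QF$ for a vertex $F$ of weight $w-1$. In particular, $A=0$ if $w=0$.
\end{prop}

\begin{proof}
Write $K=K_m$. Let $\fp$ be a prime ideal of $\C[\A_m]$, with residue field $\C(\fp)$. The localization $K_\fp$ is homotopy equivalent to a minimal complex of free modules, whose term of degree $j$ has rank $\dim H^j(K\otimes\C(\fp))$. By Lemma \ref{cohomology} and the K\"unneth formula, this complex is zero unless $\fp\in X_m$.

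Suppose that $\fp\in X_m$ and that exactly $a$ momenta vanish at $\fp$. Since $\sE$ lives in degrees at most $3$, the minimal complex lives in degrees at least $-3a-(m-a)$. The local ring is regular, so the local cohomology satisfies
\[
H^j_\fp(K_\fp)=0\qquad\text{for }j<\operatorname{ht}(\fp)-m-2a.
\]
By Lemma \ref{variety}, this bound is at least $23a-1$ for $1\leq a\leq m-2$. It equals $23m-26$ for $a=m$, and $a=m-1$ is impossible. Hence the bound is positive, except at the generic point $\xi$ of $X_m$, where it is zero.

Let $j$ be the least degree with $H^j(K)\neq0$. If $\fp$ is an associated prime of this module, then $H^j_\fp(K_\fp)=H^0_\fp(H^j(K)_\fp)\neq0$. Thus $j\geq0$, and $\xi$ is the only possible associated prime of $H^0(K)$. Consequently $H^0(K)$ injects into $H^0(K_\xi)$.

The latter module is killed by the $k_i^2$, which are homotopic to zero and generate the maximal ideal at $\xi$. Moreover, the minimal complex at $\xi$ lives in degrees at most zero. Therefore
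\[
H^0(K_\xi)=H^0(K\otimes\C(\xi))=\bigotimes_iP(k_i)^\vee.
\]
The image of $A$ in this space is its generic on-shell value, which is zero. So $A=QF$ for some $F\in K$. We take the component of $F$ of weight $w-1$ and project it to the invariants of the reductive group $O\times\mathfrak S_m$.
\end{proof}

\subsection{Contact terms}\label{sec:contact}

By a \emph{contact term} we mean an $O$-invariant polynomial in $k\in\A_m$ and the polarizations which is linear in each polarization, homogeneous of degree $0$ or $2$ in $k$, and gauge invariant. The last condition means that it vanishes at every on-shell configuration in which some polarization equals the corresponding momentum. No symmetry under permutations is required. A closed vertex of degree zero and weight $0$ or $2$ defines a contact term, for each choice of matrices in the open case.

For $m=4$, invariant theory expresses a contact term as a polynomial in scalar products. On shell, we can use as variables $k_1\cdot k_2$, $k_1\cdot k_3$, the products of two polarizations, and the products of each polarization with any two of the other three momenta. These variables are independent, since at most eleven vectors are involved and every symmetric matrix of that size is a Gram matrix in $\V$.

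\begin{lem}\label{four}
A contact term with four legs and one polarization on each leg vanishes on shell.
\end{lem}

\begin{proof}
Every monomial contains some $\e_i\cdot\e_j$. The coefficient of $\e_3\cdot\e_4$ has the form
\[
u\,(\e_1\cdot\e_2)+\sum_{i\in\{2,3\},\,j\in\{1,3\}}u_{ij}\,(\e_1\cdot k_i)(\e_2\cdot k_j),
\]
where $u$ is a function of the momenta and the $u_{ij}$ are constants. Setting $\e_1=k_1$ gives $u_{23}=u_{33}=0$ and $u=-u_{21}\,k_1\cdot k_2-u_{31}\,k_1\cdot k_3$. Setting $\e_2=k_2$ then gives $u_{31}=0$. The coefficient is thus
\[
c_{34}\big((\e_1\cdot k_2)(\e_2\cdot k_1)-(k_1\cdot k_2)(\e_1\cdot\e_2)\big)
\]
for a constant $c_{34}$, and similarly for the other pairs. Now set $\e_1=k_1$ in the whole contact term, and keep the monomials with no factor $\e_i\cdot\e_j$. We get
\begin{multline*}
c_{12}(\e_2\cdot k_1)(\e_3\cdot k_4)(\e_4\cdot k_3)+c_{13}(\e_3\cdot k_1)(\e_2\cdot k_4)(\e_4\cdot k_2)\\
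+c_{14}(\e_4\cdot k_1)(\e_2\cdot k_3)(\e_3\cdot k_2)=0.
\end{multline*}
Taking $\e_3\cdot k_1=\e_4\cdot k_1=0$ shows that $c_{12}=0$. After relabelling, the same argument gives $c_{ij}=0$ for all pairs.
\end{proof}

Consider now the closed case. For $u\in\V$ with $u^2\neq0$, let the reflection in $u^\perp$ act on $\sE$ through the second factor $W$. It preserves the pairing, and it commutes with $b$ and with $Q(k)$ for $k\in u^\perp$. A vertex, or a function of on-shell configurations, is \emph{$T$-invariant} if, for every $u$, it is invariant under this action whenever all the momenta lie in $u^\perp$. On configurations, the action reflects all the $\eb_i$ and fixes the $\e_i$.

\begin{prop}\label{contact}
Let $A$ be a contact term with $m\geq4$ legs and two polarizations $\e_i,\eb_i$ on each leg. If $A$ is $T$-invariant on shell, then it vanishes on shell.
\end{prop}

\begin{proof}
Suppose first that $m=4$. Generic momenta span a non-degenerate subspace $U$ of dimension three. The group $O(U^\perp)$ is generated by reflections, so $A$ is invariant under its action on the $\eb_i$ alone. By Witt's theorem, two generic configurations whose scalar products differ only in the $\e_i\cdot\eb_j$ are related by this action and that of $O$. Hence $A$ does not depend on the variables $\e_i\cdot\eb_j$. Expand $A$ in monomials in the $\e_i\cdot\e_j$ and $\e_i\cdot k_j$. Each coefficient is a contact term in the $\eb_i$, and vanishes by Lemma \ref{four}.

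\smallskip

We proceed by induction, with $m\geq5$. Let $z$ be an on-shell configuration for the legs $2,\dots,m$, so that $k_1=0$. We claim that the bilinear form $A(0,\e,\eb;z)$ in $\e,\eb\in\V$ is zero.

Assume for the moment that the momenta in $z$ are not all collinear. Let $k\neq0$ be null, and let $\e,\eb\in k^\perp$. By Lemma \ref{variety}(1), there is a family of on-shell configurations $(tk,\e,\eb;z(t))$ with $z(t)\to z$ as $t\to0$. Gauge invariance gives $A(0,k,\eb;z)=0$ for all $\eb\in k^\perp$. Thus every null vector is an eigenvector of the endomorphism attached to our bilinear form. As the null cone is irreducible and spans $\V$, this endomorphism is a scalar:
\[
A(0,\e,\eb;z)=(\e\cdot\eb)\,A'(z).
\]
Here $A'$ is $1/26$ times the trace, so it is an $O$-invariant polynomial of the same degree in the momenta.

If a polarization in $z$ equals its momentum, we can choose $z(t)$ with the same property, so $A'$ is gauge invariant. If the momenta of $z$ lie in $u^\perp$, we can choose $k,\e,\eb$ and the momenta of $z(t)$ in $u^\perp$, with $\e\cdot\eb=1$. So $A'$ is $T$-invariant. All these identities extend to collinear momenta by Lemma \ref{variety}(3). By induction $A'$ vanishes on shell, which proves the claim. The same holds for every leg.

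\smallskip

Now take a generic on-shell configuration with $m$ legs. Choose distinct non-zero numbers $a_1,a_2,a_3$ such that $v=a_1k_1+a_2k_2+a_3k_3$ and the six vectors $k_j,\e_j,\eb_j$, for $j=4,5$, are linearly independent. We look for null vectors $q_4,q_5$ with
\[
q_4+q_5=v,\qquad q_j\cdot k_j=q_j\cdot\e_j=q_j\cdot\eb_j=0.
\]
These conditions amount to $q_4^2=0$ and seven independent linear equations on $q_4$, one of which is $2q_4\cdot v=v^2$. The linear equations define an affine space of dimension $19$. The function $q_4^2$ is not constant on it, since isotropic subspaces of $\V$ have dimension at most $13$. The solutions therefore form a variety of dimension $18$, and we can choose one with $q_j\notin\C k_j$ for $j=4,5$.

Replace $k_i$ by $(1-a_it)k_i$ for $i=1,2,3$, and $k_j$ by $k_j+tq_j$ for $j=4,5$, keeping all the other data fixed. The momenta remain null, orthogonal to their polarizations, and of sum zero. Then $A$ becomes a polynomial in $t$ of degree at most two. By the claim, it vanishes at the three points $1/a_i$. So it vanishes at $t=0$.
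\end{proof}

\subsection{Tree amplitudes}

Let $I$ be an interaction. Consider an on-shell configuration with states $\psi_1,\dots,\psi_m$, such that $k_J=\sum_{i\in J}k_i$ is not null for $2\leq|J|\leq m-2$. By Lemma \ref{variety}(3), these configurations are dense, also among those with momenta in a given non-degenerate hyperplane. The \emph{tree amplitude} $\mathcal T_m(I)$ is the sum over trees with vertices $I$, propagators $-b/k^2$ and legs $\psi_i$.

The three-point amplitudes of gravity and Yang--Mills theory are classical; see \cite[\S\S6.5--6.6]{Po} and \cite[\S3]{HZ}. Put
\[
\mathsf t(\e)=(\e_1\cdot\e_2)(\e_3\cdot k_1)+(\e_2\cdot\e_3)(\e_1\cdot k_2)+(\e_3\cdot\e_1)(\e_2\cdot k_3).
\]
Up to a non-zero factor proportional to the coupling constant, they are
\begin{equation}\label{three}
\mathsf t(\e)\,\mathsf t(\eb)\qquad\text{and}\qquad\mathsf t(\e)\tr([T_1,T_2]T_3).
\end{equation}

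\begin{lem}\label{trees}
Equivalent interactions have the same tree amplitudes. The tree amplitudes of $I^\gr$ are $T$-invariant.
\end{lem}

\begin{proof}
We use the standard description of the amplitude as a value of the classical action. Let $\theta_i$ be commuting variables with $\theta_i^2=0$, and let $\theta_J=\prod_{i\in J}\theta_i$. Consider fields of degree zero
\[
\Psi=\sum_{J\neq\emptyset}\theta_J\,\psi_J\,e^{ik_J\cdot x},\qquad\psi_{\{i\}}=\psi_i.
\]
Call $\Psi$ a solution if the coefficient of $\theta_J$ in the equation of motion vanishes for $|J|\leq m-2$. This coefficient is $Q\psi_J+s_J$, where $s_J$ depends only on the lower terms. By \eqref{master}, $s_J$ is closed once the lower equations hold. So the recursion $\psi_J=-b\,s_J/k_J^2$ gives a solution. For this solution, the coefficient of $\theta_1\cdots\theta_m$ in the Lagrangian is $\mathcal T_m(I)$, each tree being counted $|V|-|E|=1$ times.

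Any other solution gives the same value. Indeed, the first terms at which two solutions differ are closed, hence exact by Lemma \ref{cohomology}, and can be removed by a gauge transformation. The $\psi_J$ with $|J|\geq m-1$ do not contribute, and neither do total derivatives. It follows that the amplitudes are compatible with any invertible local change of variables fixing $\Psi=0$, the states being transformed by its linear part. This proves the first assertion.

If all the momenta lie in $u^\perp$, then $\Psi$ is invariant under translations along $u$. On such fields, Buscher's transformation is an algebraic change of variables which preserves the Lagrangian \eqref{einstein} up to a total derivative \cite{Bu,MS}. It fixes the flat background and $\mathsf d$, and its linear part reflects the second index of $\mathsf e$. The auxiliary fields decouple, so the second assertion follows.
\end{proof}

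\begin{thm}\label{rigid-closed}
In the closed case, let $I$ be a $T$-invariant interaction of leading order whose three-point amplitude is a non-zero multiple of $\mathsf t(\e)\mathsf t(\eb)$. Then $I$ is equivalent to $I^\gr$ for some $\varkappa\neq0$.
\end{thm}

\begin{proof}
Choose $\varkappa$ so that the three-point amplitudes agree. Suppose we have found an interaction $I'$, equivalent to $I^\gr$, which agrees with $I$ in valences less than $m$. By \eqref{master}, the vertex $A=I_m-I'_m$ is closed. Its on-shell value is
\[
\mathcal T_m(I)-\mathcal T_m(I')=\mathcal T_m(I)-\mathcal T_m(I^\gr).
\]
This is zero for $m=3$. For $m\geq4$, both terms are $T$-invariant, the first by hypothesis and the second by Lemma \ref{trees}. By density $A$ is $T$-invariant on shell, so its on-shell value vanishes by Proposition \ref{contact}.

Proposition \ref{depth} gives $A=QF$ with $F$ of weight one. Applying $\exp\{\cdot\,,F\}$ to the action of $I'$, we get agreement in valence $m$ as well. The result follows by induction.
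\end{proof}

\begin{thm}\label{rigid-open}
In the open case, let $I$ be an interaction of leading order. Assume that $I_3$ is a single-trace vertex whose on-shell value is a non-zero multiple of $\mathsf t(\e)\tr([T_1,T_2]T_3)$. Then $I$ is the transform of $I^\YM$, for a suitable coupling constant, by
\[
F=\int\tr(a\,\bar CA\cdot A+a'\,\bar C\bar CC),
\]
where $a$ and $a'$ depend only on $I_3$.
\end{thm}

\begin{proof}
Once the coupling constant is adjusted, Proposition \ref{depth} gives $I_3-I^\YM_3=QF$ with $F$ of weight zero. We may assume that $F$ is single-trace, by applying an $\mathfrak S_3$-equivariant projection of $(\gl_r^{\otimes3})^\vee$ onto the span of $\tr(T_1T_2T_3)$ and $\tr(T_1T_3T_2)$. The only $O$-invariant cyclic words of length three and degree $-1$ in $C,A,\bar C$ are the two displayed ones.

The transform $I'$ of $I^\YM$ by $F$ has the same cubic term as $I$. So $I_4-I_4'$ is closed, of weight zero. It vanishes by Lemma \ref{four} and Proposition \ref{depth}. There are no vertices of higher valence, since they would have negative weight.
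\end{proof}

\section{The string measure}\label{sec:string}

In this section, we recall how the string integrand is obtained by sewing. We then define the measure $\nu^{\alpha'}_{g,n}$ and the effective interaction. Throughout, we put $h=\sqrt{\alpha'}$ and write $\kappa=hk$ for momenta in string units. For closed strings, our $\alpha'$ is half that of \cite{Po}.

\subsection{String vertices}

Consider curves with $m$ marked points and local coordinates, up to phase, at these points. The closed coordinate discs are assumed disjoint, and the coordinates extend slightly beyond them. A \emph{system of string vertices} is a collection of compact smooth symmetric chains $\sV_{g,m}$ of such curves, of dimension $6g-6+2m$, which satisfy the geometric master equation. This equation says that $-\partial\sV_{g,m}$ is the sum of the chains obtained by sewing one pair of discs, with all possible twists. Such systems exist \cite{CZ}.

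Given a stable graph, put a string vertex at each vertex and sew along each edge by $zw=q_e$, where $|q_e|=e^{-s_e}$ and $s_e\geq0$. The sum of the resulting cells, weighted by $1/|\Aut G|$, represents the fundamental class of $\sM_{g,n}$ \cite[\S2]{CZ}. For $G\in\sG_{g,n}$, with all vertices of genus zero, we denote by
\[
\rho_G(s)\prod_{e\in E}ds_e
\]
the integral of $\omega_{g,n}$ over the chains $\sV_{0,\val(v)}$ and the twists.

In the open case, we use open-closed string vertices with disjoint closed coordinate half-discs \cite{Z2,Cho}. The $g$-loop amplitude is the sum over oriented bordered surfaces of Euler characteristic $1-g$, with their Chan--Paton factors. We define $\rho_G$ by means of the cells in which all vertices are discs and all edges are strips, summed over the cyclic orders at the vertices. The other cells do not lie over metric graphs of genus $g$.

\subsection{Sewing}

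Let $\sH$ be the state space of $26$ free bosons and the ghosts $b,c$, at momentum $\kappa$. In the closed case we impose $b_0=\bar b_0$ and $L_0=\bar L_0$, and we put $b=b_0+\bar b_0$. In the open case we tensor with $\gl_r$ and put $b=b_0$. There is an orthogonal decomposition $\sH=\bigoplus_N\sH_N$ into finite-dimensional spaces, independent of $\kappa$ and stable under $b$ and the BRST operator $Q$, such that
\[
[Q,b]=\kappa^2+N\quad\text{on }\sH_N.
\]
The level $N$ runs through $\{-2,0,2,\dots\}$ in the closed case and $\{-1,0,1,\dots\}$ in the open case. We denote the projections by $\Pi_N$. We have $\sH_0=\sE$, with $\beta,\V,\gamma$ corresponding to the oscillators $b_{-1},\alpha_{-1},c_{-1}$.

The correlation functions, with antighost insertions, are differential forms on the space of curves with local coordinates. Let $V_m$ be their integral over the sphere vertex, or the disc vertex, with $m$ punctures. It is an $m$-linear form on $\sH$ with values in entire functions on $\A_m$. Given a graph $G$, arbitrary states on its legs, and levels $N=(N_e)_{e\in E}$, let $F_{G,N}(\kappa)$ be the contraction of the $V_{\val(v)}$ with $b\,\Pi_{N_e}$ on the edges. It is an entire function of the flow $\kappa$.

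The next statement collects the known facts that we need. For (1) and (3), see \cite{AGMV,Z1,Z2,SZ}, and \cite[Ch.~6]{Po} for the three-point functions. For (2), which is the convergence of sewing for free fields at fixed loop momenta, see \cite{AGMV,VV,DP,Tu}.

\begin{thm}[Operator formalism]\label{operator}
\begin{enumerate}
\item The $V_m$ have degree zero, are invariant under $O\times\mathfrak S_m$, and satisfy $QV+\frac12\{V,V\}=0$. They are $T$-invariant in the closed case and single-trace in the open case. On massless on-shell states, $V_3$ is a non-zero multiple of \eqref{three} plus terms of higher degree in $\kappa$.

\item Fix a point $x$ of the product of the vertices of $G$, and phases for the coordinates. Contract the forms along $G$, inserting on each edge a product of antighost zero modes and the variables $q_e$, $\tilde q_e$ raised to the left and right oscillator levels. The resulting series converges near the closed unit polydisc, uniformly in $x$, to
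\[
R(x,q,\tilde q;\kappa)\exp\big(B(x,q;\kappa)+B(\bar x,\tilde q;\kappa)\big).
\]
Here $R$ is a polynomial and $B$ a quadratic form in $\kappa$, with coefficients holomorphic in $q,\tilde q$ and continuous in $x$. When all $|q_e|=1$, the restriction of $\Re B$ to $H_1(G,\R^{26})$ is a negative multiple of the imaginary part of the period matrix of the sewn curve. In the open case the same holds for the doubled surface, without $\tilde q$ and the second term of the exponent.

\item For the given external states, and with the normalization of $\omega_{g,n}$ fixed by sewing,
\begin{equation}\label{rho}
\rho_G(s)=(-1)^{|E|}\int\sum_Ne^{-\sum_es_e(\kappa_e^2+N_e)}F_{G,N}(\kappa)\,d\ell.
\end{equation}
Here $\kappa=\kappa^0+\ell$, where $\kappa^0$ is a flow with external momenta $hp_j$ and $\ell$ runs through $H_1(G,\R^{26})$.
\end{enumerate}
\end{thm}

In (1), reflections act on all the right-moving oscillators. The $T$-invariance is an instance of Wick's theorem: on the sphere, these oscillators contract only with each other and with the momenta.

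\begin{lem}\label{estimate}
Let $\kappa^0$ vary in a compact set of flows. There are $C,\delta>0$ such that, for all $N$ and all $\ell\in H_1(G,\V)$,
\[
|F_{G,N}(\kappa^0+\ell)|\leq C\exp\big(-\delta|N|-\delta|\Re\ell|^2+C|\Im\ell|^2\big).
\]
The same holds if $b$ is omitted on some edges.
\end{lem}

\begin{proof}
When all $|q_e|=1$, the sewn curve is smooth, so the imaginary part of its period matrix is positive definite. By compactness, the real part of the exponent in Theorem \ref{operator}(2) remains uniformly negative definite on $H_1(G,\R^{26})$ over a slightly larger torus $|q_e|=|\tilde q_e|=1+\delta'$. We apply Cauchy's inequality on this torus and integrate over the vertices. The polynomial $R$ and the terms linear in $\Re\ell$ are absorbed by decreasing $\delta$.
\end{proof}

By this lemma, \eqref{rho} converges for $\Re s_e\geq0$ and gives the analytic continuation of $\rho_G$. We can therefore apply Witten's prescription \cite[\S\S2.4--2.5]{Wi}. Turning the contour at a positive value of $s_e$ would amount to choosing another system of vertices.

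\begin{defn}
The string measure is given by
\[
\int f\,d\nu^{\alpha'}_{g,n}=\sum_{G\in\sG_{g,n}}\frac1{|\Aut G|}\int_{\sigma_G}f_G(Y)\,\rho_G(iY/\alpha')\prod_{e\in E}\frac{i\,dY_e}{\alpha'}.
\]
\end{defn}

\subsection{The effective interaction}

For $m\geq3$ and arguments in $\sE$, put
\begin{equation}\label{effective}
I_m^\eff(\kappa)=\sum_{T\in\sG_{0,m}}\ \sum_{N:\text{ all }N_e\neq0}F_{T,N}(\kappa)\prod_{e\in E(T)}\frac{-1}{\kappa_e^2+N_e}.
\end{equation}
By Lemma \ref{estimate}, this is holomorphic near $0\in\A_m$. We identify it with its Taylor series, a sum of vertices of increasing weight. The following is the homotopy transfer lemma of \cite{Sen,EMSV,AHHL}.

\begin{lem}\label{transfer}
The series $I^\eff=\sum I_m^\eff$ satisfies \eqref{master}. Its cubic term is the restriction of $V_3$. In the closed case it is $T$-invariant.
\end{lem}

\begin{proof}
The operator on the edges of \eqref{effective} is $-\sum_{N\neq0}b\,\Pi_N/(\kappa^2+N)$, and its commutator with $Q$ is $\Pi_0-1$. Apply the Leibniz rule, as in Proposition \ref{gauge}. By the master equation for $V$, the terms with $-1$ on an edge cancel those with $QV$ at a vertex. The terms with $\Pi_0$ on an edge add up to $-\frac12\{I^\eff,I^\eff\}$. All sums over levels converge absolutely by Lemma \ref{estimate}. The last two assertions follow from the definition and Theorem \ref{operator}(1).
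\end{proof}

\section{The asymptotics of the string measure}\label{sec:asympt}

We now prove Theorem \ref{intro-av}, in the closed and open cases at once. Let $N_G^\eff$ be the numerator attached to $I^\eff$ in Section \ref{sec:graphs}. Then $N_G^\eff(hk)$ is a power series in $h$ whose coefficients are polynomials in $k$, and we apply $\langle\cdot\rangle_Y$ to it term by term.

\begin{thm}\label{averaging}
For every test function $f$, there is an asymptotic expansion to all orders, as $h=\sqrt{\alpha'}\to0$,
\[
\int f\,d\nu^{\alpha'}_{g,n}\sim\sum_{G\in\sG_{g,n}}\frac{h^{26g-2|E|}}{|\Aut G|}\int_{\sigma_G}f_G\,\big\langle N_G^\eff(hk)\big\rangle_Y\prod_{e\in E}(-i\,dY_e).
\]
\end{thm}

\subsection{Integration over the loop momenta}

The first step is to separate the slow variables from the fast ones.

\begin{lem}\label{slow}
There are smooth functions $A_N$ on $\R\times\sigma_G$ such that, for $h>0$,
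\[
\rho_G(iY/h^2)=(-1)^{|E|}\,h^{26g}\sum_Ne^{-i\sum_eN_eY_e/h^2}A_N(h,Y).
\]
On compact sets, each derivative of $A_N$ is $O(e^{-\delta|N|})$ for some $\delta>0$. The Taylor series of $A_N$ at $h=0$ is $\langle F_{G,N}(hk)\rangle_Y$.
\end{lem}

\begin{proof}
By Lemma \ref{estimate}, we can translate the contour in \eqref{rho} and take $\kappa^0=hk(Y)$. Then
\[
\sum_eY_e\kappa_e^2={}^t\ell M\ell+h^2\phi_G/\psi_G.
\]
Put $u(\ell)=F_{G,N}(hk(Y)+\ell)$. By the same lemma and Cauchy's inequalities, $u$ is a Schwartz function depending smoothly on $(h,Y)$. On compact sets, each Schwartz seminorm of each of its derivatives in $(h,Y)$ is $O(e^{-\delta|N|})$. Let $\hat u$ be its Fourier transform, normalized by $u(0)=\int\hat u(\zeta)\,d\zeta$. Plancherel's formula shows that the required identity holds with
\[
A_N=(4\pi i)^{-13g}\,\psi_G^{-13}\,e^{-i\phi_G/\psi_G}\int\exp\Big(\frac{ih^2}4\,{}^t\zeta M^{-1}\zeta\Big)\hat u(\zeta)\,d\zeta.
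\]
This expression is smooth, also at $h=0$, and satisfies the stated bounds. Expanding the exponential, we find that the integral has the Taylor series $(e^{-ih^2\Delta/4}F_{G,N})(hk(Y))$. It remains to compare with \eqref{fresnel}.
\end{proof}

\subsection{Averaging and proof of Theorem \ref{averaging}}

For $u\in C_c^\infty([0,\infty))$ and $|N|\geq1$, integrating by parts $J$ times gives
\begin{equation}\label{parts}
\int_0^\infty e^{-iNY/h^2}u(Y)\,\frac{-i\,dY}{h^2}
=-\frac1N\sum_{j<J}\Big(\frac{-ih^2}N\Big)^ju^{(j)}(0)+O\big(h^{2J-2}\|u^{(J)}\|_{L^1}\big).
\end{equation}
The sum is the truncated expansion of $-(N+ih^2\partial_Y)^{-1}u$ at $Y=0$.

\begin{proof}[Proof of Theorem \ref{averaging}]
By Lemma \ref{slow}, the contribution of a graph $G$ to $\int f\,d\nu^{\alpha'}_{g,n}$ is
\[
\frac{h^{26g}}{|\Aut G|}\sum_N\int e^{-i\sum_eN_eY_e/h^2}f_G(Y)\,A_N(h,Y)\prod_{e\in E}\frac{-i\,dY_e}{h^2}.
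\]
The function $f_GA_N$, extended by zero, is smooth and compactly supported on $\R_{\geq0}^E$. Let $E_N$ be the set of edges with $N_e\neq0$. We apply \eqref{parts} in each variable $Y_e$ with $e\in E_N$. The error in the integral is $O(h^{2J-2|E|}e^{-\delta|N|})$, with $J$ arbitrary. The errors made by truncating the Taylor series of $A_N$ are likewise summable over $N$. We may therefore work with formal series in $h$.

We are left with integrals over the face where $Y_e=0$ for all $e\in E_N$. If $E_N$ contains a cycle, then $\psi_G$ vanishes on this face, so $f_G$ vanishes near it and there is no contribution. Otherwise $E_N$ is a forest. The graph $G'=G/E_N$ then belongs to $\sG_{g,n}$, and its flows are in bijection with those of $G$.

Since $f_G$ is independent of $Y_e$ for small $Y_e$, the derivatives in \eqref{parts} only act on $A_N$. By \eqref{derivative}, the operator $-(N_e+ih^2\partial_{Y_e})^{-1}$ acts on its Taylor series by inserting $-(N_e+h^2k_e^2)^{-1}$ under $\langle\cdot\rangle_Y$. Writing $E'$ for the set of edges of $G'$, we find that the pair $(G,N)$ contributes
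\[
\frac{h^{26g-2|E'|}}{|\Aut G|}\int_{\sigma_{G'}}f_{G'}\,\Big\langle F_{G,N}(hk)\prod_{e\in E_N}\frac{-1}{N_e+h^2k_e^2}\Big\rangle_Y\prod_{e\in E'}(-i\,dY_e).
\]

A graph with a distinguished forest is the same as a graph $G'$ together with, at each vertex, a tree whose legs are the half-edges at that vertex. This is an equivalence of groupoids, and trees with labelled legs have no automorphisms. So the sum over $(G,E_N)$ with weights $1/|\Aut G|$ equals the sum over $G'$ and over all choices of trees, with weights $1/|\Aut G'|$. The edges of $G'$ carry $b\,\Pi_0$. By \eqref{effective}, the sum over the trees and their levels puts $I^\eff$ at each vertex. This gives $N_{G'}^\eff(hk)$, as required.
\end{proof}

\section{Convergence of the measures}\label{sec:conv}

In this last section, we identify the leading term of the expansion and prove the main theorems.

\subsection{Closed strings}

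By Lemma \ref{parity}, we can write
\[
I^\eff=I^{(0)}+I^{(2)}+I^{(4)}+\cdots,
\]
with $I^{(w)}$ of weight $w$. A non-zero $I^{(0)}$ would be a potential for the massless fields, and would dominate the limit. The next proposition shows that the contributions of the tachyon, of the massive states and of the string vertices to this potential cancel.

\begin{prop}\label{leading}
We have $I^{(0)}=0$. The series $I^{(2)}$ is an interaction, equivalent to $I^\gr$ for some $\varkappa\neq0$.
\end{prop}

\begin{proof}
By Lemma \ref{transfer}, the component of weight one of the master equation reads
\[
QI^{(0)}+\{I^{(0)},I^{(2)}\}=0.
\]
Suppose that $I^{(0)}$ vanishes in valences less than $m$. Then $I^{(0)}_m$ is closed. Its on-shell value is zero: this follows from Theorem \ref{operator}(1) if $m=3$, and from $T$-invariance and Proposition \ref{contact} if $m\geq4$. Hence $I^{(0)}_m=0$ by Proposition \ref{depth}, and $I^{(0)}=0$ by induction.

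The component of weight three of the master equation now says that $I^{(2)}$ satisfies \eqref{master}. It is $T$-invariant, and its three-point amplitude is a non-zero multiple of $\mathsf t(\e)\mathsf t(\eb)$. So Theorem \ref{rigid-closed} applies.
\end{proof}

\begin{thm}\label{main-closed}
For every system of closed string vertices, there is an interaction $I$, equivalent to $I^\gr$ for some $\varkappa\neq0$, such that
\[
(\alpha')^{-12g-1}\int f\,d\nu^{\alpha'}_{g,n}=\int f\,d\mu^I_{g,n}+O(\alpha')
\]
for $2g-2+n>0$, all massless external states and all test functions $f$. The measure $\mu^I_{g,n}$ differs from the Feynman measure of $I^\gr$ by a divergence.
\end{thm}

\begin{proof}
Take $I=I^{(2)}$, with numerators $N_G$. On $\sE'$, the weight is the degree in the momenta. Proposition \ref{leading} therefore gives
\[
N_G^\eff(hk)=h^{2|V|}\big(N_G(k)+O(h^2)\big).
\]
Since $|E|-|V|=g-1$, we have $26g-2|E|+2|V|=24g+2$ for every graph. The estimate follows from Theorem \ref{averaging}, and the last assertion from Proposition \ref{gauge}.
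\end{proof}

\subsection{Open strings}

Here no cancellation is needed, as parity excludes the terms below leading order.

\begin{thm}\label{main-open}
Fix a system of open string vertices and $r\geq2$. There are a non-zero coupling constant and numbers $a,a'$, depending only on the cubic vertex, such that
\[
(\alpha')^{n/2-11g-2}\int f\,d\nu^{\alpha'}_{g,n}=\int f\,d\mu_{g,n}+O(\alpha')
\]
for $2g-2+n>0$, all external gluons and all test functions $f$. Here $\mu_{g,n}$ is the Feynman measure of Yang--Mills theory in the gauge \eqref{fermion}.
\end{thm}

\begin{proof}
For a term of $I^\eff$ of valence $m$ and weight $w$, put $x=w+m-4$. Since $m\geq3$, we have $x\geq-1$. As $x$ is even by Lemma \ref{parity}, it is non-negative. The differential raises $x$ by one, and the bracket of terms with values $x$ and $x'$ has value $x+x'+1$. Hence the sum $I$ of the terms with $x=0$ satisfies \eqref{master}, and it is of leading order.

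By Theorems \ref{operator}(1) and \ref{rigid-open}, $I$ is the transform of $I^\YM$ by the functional $F$ of the latter theorem. As $F$ does not involve antifields, this amounts to adding it to the gauge-fixing fermion of the Feynman gauge, which gives \eqref{fermion}. Finally,
\[
N_G^\eff(hk)=h^{4|V|-2|E|-n}\big(N_G(k)+O(h^2)\big),
\]
because $\sum_v(4-\val(v))=4|V|-2|E|-n$. In Theorem \ref{averaging}, every graph thus comes with the power $h^{22g+4-n}$.
\end{proof}

\begin{remark}\label{lowdim}
The same proofs apply to a space-time of dimension $D<26$, with external momenta in $\C^D$. For open strings on branes of dimension $D$, one only restricts the loop momenta to $\R^D$.

For closed strings, compactify on a torus of fixed size in string units, such that no state with non-zero lattice momentum is massless. The remaining loop momenta are then summed over a lattice. The levels form a closed discrete subset of $\R$ of polynomial growth, and Lemma \ref{estimate} persists because the Gaussian factor also controls the lattice sum. Section \ref{sec:asympt} uses nothing more about the levels. A tree whose legs carry no lattice momentum has none on its edges, so the effective interaction is the restriction of $I^\eff$ to momenta in $\C^D$.

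The limits are therefore the Feynman measures of the dimensional reductions of the two theories, with $d\pi_G=\psi_G^{-D/2}\prod dY_e$ as in \cite{ABBF}. In the normalizing factors, $h^{26g}$ is replaced by $h^{Dg}$.
\end{remark}

\end{document}
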